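\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Notation}[Th]{Notation}
\newtheorem*{Problem}{Problem}

\begin{document}

\title[The Banach Indicatrix Theorem in Several Variables]{The Banach Indicatrix Theorem in Several Variables and Curvature of Level Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total Betti number of the level sets of a function of $d$ variables, integrated over all levels, is bounded by its $W_1^d$ norm. The bound extends to continuous functions whose Jordan-type variation, defined by local polynomial approximation, is finite. For $d=1$ it reduces to the upper estimate in Banach's indicatrix theorem. Earlier estimates in integral norms required either $d\le2$ or more than $d$ derivatives, and fewer than $d$ derivatives do not suffice. As consequences we bound the total length of the persistence barcode at the critical smoothness, and all Vitushkin variations. These results are derived from a coarea inequality of higher order: for $1\le k\le d$, the products of $k-1$ principal curvatures, integrated in absolute value over all level sets of a compactly supported function $f$, are bounded by $c(d)\int|D^kf|$.
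\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Problem (Motivation)}
Banach's indicatrix theorem \cite{Ba} states that a continuous function $f$ on $[0,1]$ satisfies
\begin{equation}\label{banach}
\int_\RR \operatorname{card} f^{-1}(t)\,dt=\operatorname{var}f .
\end{equation}
For a function on the cube $Q^d:=[0,1]^d$ the natural substitute for the cardinality of a level set is the sum $\beta$ of its Betti numbers. Thus we consider
\begin{equation}\label{ind}
I(f):=\int_\RR\beta\bigl(f^{-1}(t)\bigr)\,dt .
\end{equation}

A substitute for the right-hand side of \eqref{banach} was proposed by A.~Brudnyi and Yu.~Brudnyi \cite{BB}. Let $E_d(f;Q)$ be the uniform distance on a cube $Q$ from $f$ to the polynomials of degree at most $d-1$, and put
\begin{equation}\label{var}
|f|_V:=\sup_\pi\sum_{Q\in\pi}E_d(f;Q),
\end{equation}
where $\pi$ ranges over finite families of axis-parallel subcubes of $Q^d$ with disjoint interiors. It is proved in \cite[Sec.~2.2]{BB} that, for continuous $f$, this variation is equivalent to the total mass of the distributional derivative $D^df$. The quantities $I(f)$ and $\int|D^df|$ behave alike: both are invariant under dilations of the variable, and both add up over bumps with disjoint supports. This leads to the following question, which is not treated in \cite{BB}.

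\begin{Problem}
Do $d$ integrable derivatives control the topology of level sets? That is, is it true that $I(f)\le c(d)\,(|f|_V+\osc f)$?
\end{Problem}

The oscillation is needed because $|f|_V$ vanishes on polynomials of degree $d-1$. The Problem is the borderline case left out by the known estimates, see Section~1.2. To the best of our knowledge it has been open for $d\ge3$, even with $L_1$ replaced by $L_p$, $p<\infty$. We solve it in all dimensions. The main results are as follows.\smallskip

\noindent(a) The answer to the Problem is affirmative, and the analogous estimate holds on closed manifolds, see Theorem~\ref{thB}.\smallskip

\noindent(b) The total length of the finite bars in the persistence barcode of a function on a closed $d$-manifold is bounded by its $W_1^d$ norm, see Corollary~\ref{corbar}.\smallskip

\noindent(c) If $f\in C^d(\RR^d)$ has compact support and $K$ is the Gauss--Kronecker curvature of its level sets, then
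\[
\int_\RR dt\int_{\{f=t\}}|K|\,d\cH^{d-1}\le c(d)\int_{\RR^d}|D^df|\,dx .
\]
There is a similar inequality for each order $k\le d$, and for $k=1$ it is the coarea formula, see Theorem~\ref{thA}.\smallskip

The proof starts from the idea behind \eqref{var}. One replaces $f$ locally by polynomials of degree $d-1$, and the errors made on disjoint cubes add up to at most a constant times $\int|D^df|$. Polynomials have bounded complexity, so this controls any one generation of cubes. The difficulty is that $I(f)$ involves all generations at once. For $f=\max(x_1,0)^{d-1}$, every generation of cubes centered on the critical hyperplane contributes the same amount to the sum in \eqref{var}.

We therefore connect the local polynomials by specially chosen segments. At scale $r$ these segments pass only through points where the two largest terms among $r^j|D^jf|$, $1\le j<d$, are comparable. A given point has this property for a bounded number of dyadic scales. Hence the errors from all scales add up as if they came from boundedly many families of disjoint cubes.

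\subsection{Historical Remarks}
We mention only the work closest to our results and methods.\smallskip

\noindent(a) {\em Kronrod--Vitushkin variations.} The integral of the number of components of level sets was introduced by Kronrod \cite{Kr} for $d=2$. Vitushkin \cite{Vi} defined it for all $d$, together with its averages over plane sections; see also \cite{Iv}. These variations were shown to be finite under uniform bounds on derivatives. Yomdin \cite{Yo} estimated all Betti numbers of the fibers of smooth maps, again in terms of uniform norms.\smallskip

\noindent(b) {\em Estimates in Sobolev norms.} On closed surfaces, L.~Polterovich and Sodin \cite{PS} bounded $I(f)$ by $C(\|f\|_2+\|\Delta f\|_2)$, using the turning of the normal along level curves. I.~Polterovich, L.~Polterovich and Stojisavljevi\'c \cite{PPS} transferred this bound to barcodes and proposed higher-dimensional versions for Laplace eigenfunctions.

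The strongest result known to us in higher dimensions is due to Buhovsky, Payette, I.~Polterovich, L.~Polterovich, Shelukhin and Stojisavljevi\'c \cite{B+}. For $k>d/p$ they bound the number of bars longer than $\delta$ by
\begin{equation}\label{weak}
C\bigl(\|f\|_{W_p^k}/\delta\bigr)^{d/k}+C' .
\end{equation}
This controls the total length of the bars when $k>d$. For $k=d$, $p>1$ the resulting integral in $\delta$ diverges logarithmically, and the case $k=d$, $p=1$ is excluded.\smallskip

\noindent(c) {\em Morse--Sard theorem.} Bourgain, Korobkov and Kristensen \cite{BKK} proved that almost every level set of a function in $W_1^d(\RR^d)$ is a finite union of compact $C^1$ manifolds. We show that the number of these manifolds and their Betti numbers are integrable functions of the level.\smallskip

\noindent(d) {\em Sources of the method.} Besides \cite{BB}, we borrow the following ideas. Combining polynomial approximation with B\'ezout's theorem goes back to \cite{Vi,Yo}. Passing from curvature to Betti numbers is due to Chern and Lashof \cite{CL}. Chains of cubes of growing size and Maz'ya's truncation are standard in the theory of Poincar\'e inequalities, see \cite{HK}. The fact that a function is nearly homogeneous at all but boundedly many scales underlies quantitative stratification, see \cite{CNV}.

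\subsection{Basic Definitions}

\begin{Notation}
The Euclidean norm of a vector, matrix or tensor is denoted by $|\cdot|$. The closed ball with center $y$ and radius $r$ is $B(y,r)$. For a matrix $S$, we write $\Lambda^jS$ for the matrix of its minors of order $j$, with $\Lambda^0S:=1$. Recall that $\Lambda^j(ST)=\Lambda^jS\,\Lambda^jT$.

A closed manifold is a compact smooth manifold without boundary. Let $X$ be $Q^d$ or a closed manifold. Then $BV^k(X)$ consists of the functions whose derivatives of order at most $k$ are finite measures. Derivatives are taken in the interior of the cube or in a fixed finite atlas. The norm is the sum of the total masses, so on $W_1^k(X)$ it is the Sobolev norm.

The letter $c$ denotes constants depending only on $d$, unless other parameters are shown. The letter $C$ denotes constants that may also depend on $X$.
\end{Notation}

\subsubsection{Curvature integrals}
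At a point where $\nabla f\neq0$ put
\[
\nu_f:=\frac{\nabla f}{|\nabla f|},\qquad \Pi:=\mathrm{Id}-\nu_f\otimes\nu_f,\qquad A_f:=\frac{\Pi\,D^2f\,\Pi}{|\nabla f|}.
\]
Up to sign, the eigenvalues $\kappa_1,\dots,\kappa_{d-1}$ of $A_f$ on $\nu_f^\perp$ are the principal curvatures of the level set through the point. Hence
\[
|\Lambda^mA_f|^2=\sum_{i_1<\dots<i_m}(\kappa_{i_1}\cdots\kappa_{i_m})^2,\qquad |\Lambda^{d-1}A_f|=|K| .
\]

\begin{Def}
For $0\le m\le d-1$ let $F_m(f):=|\nabla f|\,|\Lambda^mA_f|$ where $\nabla f\ne0$, and $F_m(f):=0$ elsewhere. The curvature integral of order $m$ is
\begin{equation}\label{Km}
\cK_m(f):=\int_\RR dt\int_{\{f=t,\ \nabla f\neq0\}}|\Lambda^mA_f|\,d\cH^{d-1}=\int F_m(f)\,dx .
\end{equation}
\end{Def}

The last equality is the coarea formula. On a Riemannian manifold we use the same definition with the covariant Hessian.

\subsubsection{Betti numbers}
Fix a field of coefficients. For a compact set $Y$ let $\beta(Y)\le\infty$ be the total dimension of its \v Cech cohomology $\check H^*(Y)$. For compact manifolds this is the usual sum of Betti numbers. In general it is finite only if $Y$ has finitely many components, and it bounds their number. Integrals such as \eqref{ind} are understood as upper integrals; our proofs give measurable majorants.

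\subsection{Outline of the Paper}
Section~2 contains the statements: Subsection~2.1 concerns curvature, and Subsection~2.2 concerns topology. The main inequality is proved in Section~3. It is transferred to manifolds in Section~4, and the topological results are derived from it in Section~5.

\section{Formulation of the Main Results}

\subsection{Curvature of Level Sets}

\begin{Th}\label{thA}
Let $1\le k\le d$, and let $f\in C^k(\RR^d)$ have compact support. Then
\begin{equation}\label{main}
\cK_{k-1}(f)\le c(d)\int_{\RR^d}|D^kf|\,dx .
\end{equation}
\end{Th}

\begin{Cor}\label{corM}
Let $X$ be a closed Riemannian manifold of dimension $d$, and let $1\le k\le d$. Then $\cK_{k-1}(f)\le C\|f\|_{W_1^k(X)}$ for all $f\in C^k(X)$.

In particular, if $f$ is a linear combination of Laplace eigenfunctions with eigenvalues at most $\lambda$, then $\cK_{k-1}(f)\le C(1+\lambda)^{k/2}\|f\|_{L_2(X)}$.
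\end{Cor}

\begin{Rem}
For $k=1,2$ inequality \eqref{main} is immediate, since $F_0(f)=|\nabla f|$ and $F_1(f)\le|D^2f|$. For $k=3$ it can also be obtained by integrating the Bochner formula for $\Delta|\nabla f|$, in the manner of Sternberg and Zumbrun \cite{SZ}. That argument bounds the larger integral $\int|\nabla f|\,|A_f|^2$.

For $k\ge4$ one cannot replace $|\Lambda^{k-1}A_f|$ by $|A_f|^{k-1}$. Indeed, suppose $f=x_1^2+x_2^2=:\varrho^2$ near the origin. Then $|\nabla f|\,|A_f|^{k-1}=2\varrho^{2-k}$, which is not locally integrable.
\end{Rem}

\subsection{Indicatrix Theorem}

\begin{Th}\label{thB}
Let $X$ be $Q^d$ or a closed manifold of dimension $d$, and let $f\in BV^d(X)$ be continuous. Then
\begin{equation}\label{B1}
\int_\RR\beta(\{f=t\})\,dt+\int_{\min f}^{\max f}\beta(\{f\le t\})\,dt\le C\,\|f\|_{BV^d(X)} .
\end{equation}
For $X=Q^d$ the right-hand side can be replaced by $c(d)\,(|f|_V+\osc f)$.
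\end{Th}

For $d\ge2$ every function in $BV^d$ has a continuous representative \cite[Sec.~2]{BB}, so continuity is no restriction.

\begin{Cor}\label{corbar}
Let $f$ be a Morse function on a closed manifold $X$ of dimension $d$. The lengths of the finite bars in its sublevel set barcode, taken over all homological degrees, add up to at most $C\|f\|_{W_1^d(X)}$.
\end{Cor}

This gives the estimate \eqref{weak} in the excluded case $k=d$, $p=1$. For $k=d$ and every $p\geq1$, it also upgrades that weak-type bound to a bound on the sum of the lengths.

The next statement covers all Vitushkin variations. In it, $dL$ is the motion invariant measure on the affine $k$-planes of $\RR^d$.

\begin{Cor}\label{corVit}
Let $1\le k\le d$. Let $f\in C(\RR^d)$ have compact support, and let $D^kf$ be a finite measure. Then
\[
\int dL\int_{\RR\setminus\{0\}}\beta\bigl(L\cap\{f=t\}\bigr)\,dt\le c(d)\,|D^kf|(\RR^d).
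\]
\end{Cor}

\begin{Rem}
The order $d$ in Theorem~\ref{thB} cannot be lowered. Let $\phi\neq0$ be a smooth radial bump supported inside $Q^d$, and put
\[
f_N(x):=N^{-s}\sum_{j\in\{0,\dots,N-1\}^d}\phi(Nx-j).
\]
These functions are bounded in the H\"older space of order $s$, while $I(f_N)=N^{d-s}I(\phi)$. Since $W_1^d\subset W_1^{d-1}$ contains $W_p^d$ for every $p\ge1$ on $X$, the theorem also covers all these spaces. Our constants are not explicit, because Proposition~\ref{escape} is proved by compactness.
\end{Rem}

\section{Proof of Theorem \ref{thA}}

The cases $k=1,2$ being trivial, we assume that $m:=k-1\ge2$ and write $F:=F_m$. Let $\cP$ be the space of polynomials of degree at most $m$ on $\RR^d$, taken modulo constants. We equip it with the norms
\[
\|P\|_{y,r}:=\max_{1\le j\le m}r^j|D^jP(y)|,\qquad y\in\RR^d,\ r>0 .
\]
By Taylor's formula,
\begin{equation}\label{shift}
\|P\|_{z,r}\le c(d,L)\,\|P\|_{y,r}\qquad\text{if }|z-y|\le Lr .
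\end{equation}

\subsection{Auxiliary Results}

\subsubsection{Curvature of polynomials}
We first show that $P\mapsto F(P)$ is a Lipschitz map from $\cP$ to $L_1$ on every ball. The essential point is that this holds regardless of the critical set of $P$.

\begin{Lm}\label{bezout}
Let $P\in\cP$, $0\le j\le m$, and let $Q$ be an axis-parallel cube of side $\ell$. Then
\[
\int_{Q\cap\{\nabla P\ne0\}}|\Lambda^jD\nu_P|\,dx\le c\,\ell^{\,d-j}.
\]
\end{Lm}

\begin{proof}
The case $j=0$ is trivial. For $j\geq1$ it suffices to treat one minor. This minor is the Jacobian of $j$ components $\psi=(\nu_{i_1},\dots,\nu_{i_j})$ of $\nu_P$ with respect to $j$ of the variables. Denote these variables by $x'$, and fix the others.

By the area formula, the integral of $|\det D_{x'}\psi|$ in $x'$ equals $\int_{[-1,1]^j}n(a)\,da$. Here $n(a)$ is the number of nondegenerate solutions of $\psi(x')=a$ in the slice. Each of them, together with $w=|\nabla P|>0$, is a nondegenerate solution of the polynomial system
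\[
w^2=|\nabla P|^2,\qquad \partial_{i_l}P=a_l\,w\quad(1\le l\le j)
\]
in the $j+1$ unknowns $(x',w)$. By B\'ezout's theorem the number of nondegenerate solutions of a square polynomial system is at most the product of the degrees \cite[Sec.~11.5]{BCR}. Hence $n(a)\le2m^{j+1}$. It remains to integrate over the other $d-j$ variables.
\end{proof}

\begin{Lm}\label{deriv}
Let $P,R\in\cP$ and $P_s:=P+sR$. If $\nabla P_s(x)\ne0$ for all $s\in[0,1]$, then at the point $x$
\[
|F(P_1)-F(P_0)|\le c\int_0^1\bigl(|\nabla R|\,|\Lambda^mD\nu_{P_s}|+|D^2R|\,|\Lambda^{m-1}D\nu_{P_s}|\bigr)\,ds .
\]
\end{Lm}

\begin{proof}
Write $u=\nabla P_s(x)$ and $H=D^2P_s(x)$, and let $\Pi$ be the orthogonal projection onto $u^\perp$. Then $D\nu_{P_s}=\Pi H/|u|$, and $F(P_s)=|\Phi(u,H)|$, where
\[
\Phi(u,H):=|u|^{1-m}\Lambda^m(\Pi H\Pi)=|u|^{1-m}\,\Lambda^m\Pi\;\Lambda^mH\;\Lambda^m\Pi .
\]

The derivative of $\Lambda^m\Pi$ with respect to $u$ is bounded by $c/|u|$. When the product is differentiated in $u$, at least one factor $\Lambda^m\Pi$ remains next to $\Lambda^mH$. Since $H$ is symmetric, $|\Lambda^m(H\Pi)|=|\Lambda^m(\Pi H)|$. Therefore
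\[
|D_u\Phi|\le c\,|u|^{-m}|\Lambda^m(\Pi H)|=c\,|\Lambda^mD\nu_{P_s}| .
\]

The derivative of a minor of order $m$ with respect to an entry is, up to sign, a minor of order $m-1$. Therefore
\[
|D_H\Phi|\le c\,|u|^{1-m}|\Lambda^{m-1}(\Pi H\Pi)|\le c\,|\Lambda^{m-1}D\nu_{P_s}| .
\]
The lemma follows by integration in $s$.
\end{proof}

\begin{Prop}\label{lip}
Let $P,P'\in\cP$, $y\in\RR^d$ and $r>0$.

{\rm(a)} For every $L\ge1$,
\[
\int_{B(y,Lr)}|F(P)-F(P')|\,dx\le c(d,L)\,r^{d-k}\,\|P-P'\|_{y,r}.
\]

{\rm(b)} Suppose that $\|P\|_{y,r}=r|\nabla P(y)|>0$. Then $F(P)(y)\le c\,r^{-k}\|P\|_{y,r}$. If also $\|P-P'\|_{y,r}\le\frac12\|P\|_{y,r}$, then
\[
|F(P)(y)-F(P')(y)|\le c\,r^{-k}\|P-P'\|_{y,r}.
\]
\end{Prop}

\begin{proof}
Put $R:=P'-P$.

(a) For $v\in\RR^d$ let $P^v(x):=P(x)+v\cdot x$. For a fixed $x$, the vectors $v$ such that $\nabla(P^v+sR)(x)=0$ for some $s\in[0,1]$ form a segment, which is a null set. By Fubini's theorem, for almost every $v$ Lemma~\ref{deriv} applies to $P^v,R$ at almost every $x$.

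Integrate its inequality over the ball, and use \eqref{shift} and Lemma~\ref{bezout}. We get
\begin{align*}
\int_{B(y,Lr)}|F(P^v)-F(P'^{\,v})|\,dx&\le c(d,L)\,\|R\|_{y,r}\bigl(r^{-1}r^{d-m}+r^{-2}r^{d-m+1}\bigr)\\
&=2c(d,L)\,r^{d-k}\|R\|_{y,r}.
\end{align*}
Now let $v\to0$ through such values. If $P$ is not constant, then $\nabla P\neq0$ almost everywhere, so $F(P^v)\to F(P)$ almost everywhere. If $P$ is constant, then $F(P^v)=F(P)=0$. The same holds for $P'$, and Fatou's lemma gives (a).

(b) We have $|A_P(y)|\le|D^2P(y)|/|\nabla P(y)|\le1/r$, which gives the first estimate. Under the additional assumption, for $0\le s\le1$,
\[
r|\nabla P_s(y)|\ge\tfrac12\|P\|_{y,r},\qquad r^2|D^2P_s(y)|\le\tfrac32\|P\|_{y,r}.
\]
Hence $|D\nu_{P_s}(y)|\le3/r$, and the second estimate follows from Lemma~\ref{deriv}.
\end{proof}

\subsubsection{Balanced scales}
We attach two quantities to a polynomial and a point.

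\begin{Def}
Let $P\in\cP$ be nonzero. The {\em balance} $b(P;y,r)\in[0,1]$ is the ratio of the second largest to the largest of the $m$ numbers $r^j|D^jP(y)|$, $1\le j\le m$. We put $b(0;y,r):=0$. If $\nabla P(y)\ne0$, the {\em radius} of $P$ at $y$ is
\[
\rho(P;y):=\min_{2\le j\le m}\left(\frac{|\nabla P(y)|}{|D^jP(y)|}\right)^{1/(j-1)}\in(0,\infty].
\]
If $\nabla P(y)=0$, we put $\rho(P;y):=0$.
\end{Def}

The balance is continuous in $(P,y)$ where $P\neq0$. The radius is continuous in $(P,y)$ where $\nabla P(y)\ne0$. Moreover,
\begin{equation}\label{dom}
\rho(P;y)\ge r\quad\Longrightarrow\quad\|P\|_{y,r}=r|\nabla P(y)|>0 .
\end{equation}
A number of the form $2^i$, $i\in\mathbb Z$, is called {\em dyadic}.

\begin{Lm}\label{count}
For given $P$, $y$ and $\varepsilon\in(0,1)$, there are at most $m^2(1+\log_2\frac1\varepsilon)$ dyadic $r$ with $b(P;y,r)\ge\varepsilon$.
\end{Lm}

\begin{proof}
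For each such $r$ there are $i<j$ with $D^iP(y)\neq0$ and
\[
\varepsilon\le r^{j-i}\,|D^jP(y)|/|D^iP(y)|\le1/\varepsilon .
\]
For a given pair $i<j$ this holds for at most $1+2\log_2\frac1\varepsilon$ dyadic $r$.
\end{proof}

The next result says that one can always move to a point of larger radius along a segment on which the current scale stays balanced. The segment is allowed to cross the critical set.

\begin{Prop}\label{escape}
There are $\varepsilon\in(0,\frac12)$ and $L\ge1$, depending only on $d$ and $m$, with the following property. Suppose that $r\le\rho(P;y)\le4r$. Then there is a point $w\in B(y,Lr)$ such that, whenever $y'\in B(w,\varepsilon r)$ and $\|P'-P\|_{y,r}\le\varepsilon\|P\|_{y,r}$,
\begin{enumerate}
\item[(i)] $b(P';z,r)\ge\varepsilon$ for every $z$ in the segment $[y,y']$;
\item[(ii)] $2r\le\rho(P';y')\le8r$.
\end{enumerate}
\end{Prop}

\begin{proof}
After a translation, a dilation and a multiplication by a constant, we may assume that $y=0$, $r=1$ and $\|P\|_{0,1}=1$. By \eqref{dom}, $P$ then lies in the compact set
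\[
\mathcal S:=\{P\in\cP:\ |\nabla P(0)|=1,\ 1\le\rho(P;0)\le4\}.
\]

Fix $P_0\in\mathcal S$. Its degree $n$ is at least $2$, because its radius at $0$ is finite. Let $h$ be its homogeneous part of degree $n$, and choose a unit vector $e$ with $\nabla h(e)\ne0$. The tensor $T:=D^{n-1}h(e)$ is nonzero, since otherwise repeated use of Euler's identity would give $\nabla h(e)=0$. Replacing $e$ by $-e$ changes the sign of $T$, so we may assume that $\langle D^{n-1}P_0(0),T\rangle\ge0$. Then
\[
D^{n-1}P_0(te)=D^{n-1}P_0(0)+tT\ne0\qquad\text{for }t>0 .
\]
In addition, $\nabla P_0(0)\ne0$, and $D^nP_0$ is a nonzero constant. So at each point of the ray, derivatives of two different orders are nonzero. In other words,
\begin{equation}\label{ray}
b(P_0;te,1)>0\qquad\text{for all }t\ge0 .
\end{equation}

The function $t\mapsto\rho(P_0;te)$ is finite and continuous. At the zeros of $\nabla P_0$ this follows from the bound $\rho\le(|\nabla P_0|/|D^nP_0|)^{1/(n-1)}$. Its value at $t=0$ is at most $4$. As $t\to\infty$ it tends to infinity, because $|\nabla P_0(te)|\sim t^{n-1}|\nabla h(e)|$, while $|D^jP_0(te)|=O(t^{n-j})$ for $j\le n$. Hence there is a point $w=w(P_0)$ on the ray with $\rho(P_0;w)=5$.

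By \eqref{ray}, continuity, and compactness of $[0,w]$, there is $\varepsilon_0=\varepsilon_0(P_0)\in(0,\frac12)$ with the following property. If $\|P'-P_0\|_{0,1}\le2\varepsilon_0$ and $|y'-w|\le\varepsilon_0$, then $b(P';z,1)\ge\varepsilon_0$ on $[0,y']$ and $2\le\rho(P';y')\le8$.

Finitely many of the open balls $\{\|P-P_0\|_{0,1}<\varepsilon_0(P_0)\}$ cover $\mathcal S$. Let $\varepsilon$ be the least of the corresponding numbers $\varepsilon_0$, and let $L\geq 1$ bound the corresponding $|w|$. For $P\in\mathcal S$ take $w=w(P_0)$, where $P_0$ is the center of a covering ball that contains $P$.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}
Fix $\varepsilon$ and $L$ from Proposition~\ref{escape}, and put $L_1:=L+1$. From now on $r$ is dyadic. Let $T_y\in\cP$ be the Taylor polynomial of $f$ of degree $m$ at $y$. Since $m\ge2$,
\begin{equation}\label{jet}
F(f)(x)=F(T_x)(x).
\end{equation}

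Consider the Borel sets
\[
G_r:=\{z\in\RR^d:\ b(T_z;z,r)\ge\varepsilon\}.
\]
By Lemma~\ref{count},
\begin{equation}\label{overlap}
\sum_r\chi_{G_r}\le c .
\end{equation}
We define the cost of a segment at scale $r$ by
\[
\delta_r(y,y'):=r^m\int_{[y,y']\cap G_r}|D^kf|\,d\cH^1 .
\]
Write $y'=y+a$, parametrize the segment, and integrate first in $y$. This gives
\[
\iint_{|y-y'|\le L_1r}\delta_r(y,y')\,dy\,dy'=r^m\int_{|a|\le L_1r}|a|\,da\int_{G_r}|D^kf|\,dx\le c\,r^{d+k}\int_{G_r}|D^kf|\,dx .
\]
Together with \eqref{overlap}, this yields
\begin{equation}\label{total}
\sum_r r^{-d-k}\iint_{|y-y'|\le L_1r}\delta_r(y,y')\,dy\,dy'\le c\int_{\RR^d}|D^kf|\,dx .
\end{equation}

Let $\cD_r$ be a partition of $\RR^d$ into half-open cubes of diameter $\varepsilon r/2$. We call a point $y$ {\em $r$-active} if $r\le\rho(T_y;y)\le4r$. Active points lie in $\operatorname{supp}f$.

\begin{Lm}\label{link}
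For every $r$-active point $y$ there is a cube $Q'\in\cD_{2r}$, $Q'\subset B(y,L_1r)$, such that each $y'\in Q'$ satisfies at least one of the following conditions:
\begin{enumerate}
\item[(A)] $\|T_y\|_{y,r}\le c\,\delta_r(y,y')$;
\item[(B)] $y'$ is $2r$-active, and $\|T_{y'}-T_y\|_{y,r}\le\min\{c\,\delta_r(y,y'),\ \frac12\|T_y\|_{y,r}\}$.
\end{enumerate}
\end{Lm}

\begin{proof}
Apply Proposition~\ref{escape} to $P=T_y$. Let $Q'\in\cD_{2r}$ be the cube containing $w$, so that $Q'\subset B(w,\varepsilon r)$. Fix $y'\in Q'$. Let $z^*$ be the first point $z$ of $[y,y']$, starting from $y$, at which
\begin{equation}\label{stop}
\|T_z-T_y\|_{y,r}=\varepsilon\|T_y\|_{y,r}.
\end{equation}
If there is no such point, put $z^*:=y'$. For each $z\in[y,z^*]$, assertion (i) of the proposition applies with $P'=T_z$. It shows that $[y,z^*]\subset G_r$.

The derivative of the map $z\mapsto T_z$ in a unit direction $e$ is the polynomial
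\[
x\mapsto\frac1{m!}\,D^kf(z)[e,x-z,\dots,x-z].
\]
By \eqref{shift}, for $z\in[y,y']$ its norm $\|\cdot\|_{y,r}$ is at most $c\,r^m|D^kf(z)|$. Integrating along $[y,z^*]$, we obtain
\[
\|T_{z^*}-T_y\|_{y,r}\le c\,\delta_r(y,y').
\]
If \eqref{stop} holds at $z^*$, this is (A). Otherwise $z^*=y'$ and $\|T_{y'}-T_y\|_{y,r}<\varepsilon\|T_y\|_{y,r}$. Then (B) follows from assertion (ii) of the proposition with $P'=T_{y'}$.
\end{proof}

Next we choose a point $y_Q\in Q$ in every cube $Q$ of every $\cD_r$. Let the points be independent and uniformly distributed, and consider
\begin{align*}
S_1&:=\sum_r r^{-k}\sum_{Q'\in\cD_{2r}}\ \int_{B(y_{Q'},L_1r)}\delta_r(x,y_{Q'})\,dx,\\
S_2&:=\sum_r r^{d-k}\sum_{\substack{Q\in\cD_r,\ Q'\in\cD_{2r}\\ |y_Q-y_{Q'}|\le L_1r}}\delta_r(y_Q,y_{Q'}).
\end{align*}
The cubes of $\cD_r$ and $\cD_{2r}$ have volume comparable to $r^d$. So the expectations of $S_1$ and $S_2$ are at most $c$ times the left-hand side of \eqref{total}.

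The expected number of cubes $Q\in\cD_r$ with $y_Q\in\operatorname{supp}f$ is at most $c\,r^{-d}|\operatorname{supp}f|$, and this is summable over $r\ge1$. Hence we can fix the points $y_Q$ so that
\begin{equation}\label{S}
S_1+S_2\le c\int_{\RR^d}|D^kf|\,dx
\end{equation}
and so that, for all sufficiently large $r$, no point $y_Q$ with $Q\in\cD_r$ is active.

Call a cube $Q\in\cD_r$ {\em active} if $y_Q$ is $r$-active. For each active cube fix a cube $Q'\in\cD_{2r}$ given by Lemma~\ref{link} for $y=y_Q$. Put $P_Q:=T_{y_Q}$, and define $\widetilde P_Q$ as follows.

If (B) holds for $y'=y_{Q'}$, then $Q'$ is active. In this case we call $Q'$ the {\em successor} of $Q$ and put $\widetilde P_Q:=P_{Q'}$. If (B) fails, then $Q$ has no successor, and we put $\widetilde P_Q:=0$. In both cases
\[
\|P_Q-\widetilde P_Q\|_{y_Q,r}\le c\,\delta_r(y_Q,y_{Q'}).
\]
Define
\[
g_Q:=|F(P_Q)-F(\widetilde P_Q)|\,\chi_{B(y_Q,L_1r)} .
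\]
Proposition~\ref{lip}\,(a) gives
\begin{equation}\label{gQ}
\sum_{Q\ \mathrm{active}}\int_{\RR^d}g_Q\,dx\le c\,S_2 .
\end{equation}

We claim that for every $x\in\RR^d$
\begin{equation}\label{point}
F(f)(x)\le c\sum_r r^{-k}\sum_{\substack{Q'\in\cD_{2r}\\ |x-y_{Q'}|\le L_1r}}\delta_r(x,y_{Q'})+\sum_{Q\ \mathrm{active}}g_Q(x).
\end{equation}

We may assume that $F(f)(x)>0$. Then $\nabla f(x)\ne0$ and $D^2f(x)\neq0$, so $0<\rho(T_x;x)<\infty$. Hence $x$ is $r$-active for some dyadic $r$. Let $Q_1\in\cD_{2r}$ be the cube given by Lemma~\ref{link} for $y=x$, and take $y'=y_{Q_1}$.

If (A) holds, then \eqref{jet}, \eqref{dom} and Proposition~\ref{lip}\,(b) give $F(f)(x)\le c\,r^{-k}\delta_r(x,y_{Q_1})$. This implies \eqref{point}.

If (B) holds, then $Q_1$ is active, and the same three facts give
\begin{equation}\label{first}
F(f)(x)\le c\,r^{-k}\delta_r(x,y_{Q_1})+F(P_{Q_1})(x).
\end{equation}
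Let $Q_2,Q_3,\dots$ be the consecutive successors of $Q_1$, so that $Q_i\in\cD_{2^ir}$. There are no active cubes at large scales, so this sequence ends at some $Q_N$, $N\geq1$, and $\widetilde P_{Q_N}=0$. Moreover,
\[
|x-y_{Q_i}|\le L_1(r+2r+\dots+2^{i-1}r)\le L_12^ir .
\]
Thus $x$ lies in the ball appearing in the definition of each $g_{Q_i}$. Since $F(0)=0$, telescoping gives
\[
F(P_{Q_1})(x)=\sum_{i=1}^N\bigl(F(P_{Q_i})(x)-F(\widetilde P_{Q_i})(x)\bigr)\le\sum_{i=1}^Ng_{Q_i}(x).
\]
Together with \eqref{first}, this proves \eqref{point}.

Finally, integrate \eqref{point} over $\RR^d$ and use \eqref{gQ} and \eqref{S}:
\[
\cK_{k-1}(f)=\int_{\RR^d}F(f)\,dx\le c\,(S_1+S_2)\le c\int_{\RR^d}|D^kf|\,dx .
\]
Theorem~\ref{thA} is proved.\qed

\section{Proof of Corollary \ref{corM}}

The case $k=1$ is the coarea formula, so let $k\ge2$. Expanding the minors of a sum of two matrices gives
\begin{equation}\label{expand}
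|\Lambda^j(S+S')|\le c\sum_{i=0}^j|\Lambda^iS|\,|S'|^{j-i}.
\end{equation}

Cover $X$ by finitely many compact sets, each contained in a coordinate chart, and let $E$ be one of them. In coordinates, the covariant Hessian of $f$ is $D^2f-\sum_l\Gamma^l\partial_lf$, where the matrices $\Gamma^l$ of Christoffel symbols are bounded on $E$. The Riemannian and Euclidean metrics are comparable on $E$.

Consequently, the Riemannian second fundamental form of a level set, regarded as a bilinear form on its tangent space, is a bounded multiple of the Euclidean one plus a bounded form. By \eqref{expand}, the Riemannian density $F_{k-1}(f)$ is bounded on $E$ by
\[
C\sum_{j=0}^{k-1}F_j(\chi f).
\]
Here the $F_j$ are the Euclidean densities, and $\chi$ is a smooth cutoff supported in the chart and equal to $1$ near $E$. Apply Theorem~\ref{thA} to $\chi f$ with the orders $1,\dots,k$, and sum over the sets $E$. This proves the first assertion.

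The second assertion follows from $\|f\|_{W_1^k}\le C\|f\|_{W_2^k}\le C(1+\lambda)^{k/2}\|f\|_{L_2}$.\qed

\section{Proofs of Theorem \ref{thB} and Corollaries \ref{corbar}, \ref{corVit}}

\subsection{Auxiliary Results}
We use two standard properties of \v Cech cohomology of compact sets, see \cite[Ch.~X]{ES}. The first is the Mayer--Vietoris sequence, which gives
\begin{align}
\beta(Y_1)+\beta(Y_2)&\le\beta(Y_1\cup Y_2)+\beta(Y_1\cap Y_2),\label{MV1}\\
\beta(Y_1\cap Y_2)&\le\beta(Y_1)+\beta(Y_2)+\beta(Y_1\cup Y_2).\label{MV2}
\end{align}
The second is continuity: if compact sets $Y_i$ decrease to $Y$, then $\check H^*(Y)=\varinjlim\check H^*(Y_i)$.

We also use the Chern--Lashof inequality \cite{CL}. For a closed smooth submanifold $\Sigma\subset\RR^N$ it states that
\begin{equation}\label{CL}
\beta(\Sigma)\le\frac1{|S^{N-1}|}\int|\det A_\xi|\,d\xi .
\end{equation}
The integral is over the unit normal bundle of $\Sigma$, and $A_\xi$ is the shape operator in the direction $\xi$.

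\begin{Lm}\label{smooth}
{\rm(a)} If $g\in C^\infty(\RR^d)$ has compact support, then
\[
\int_{\RR\setminus\{0\}}\beta(\{g=t\})\,dt+\int_\RR\beta(Q^d\cap\{g=t\})\,dt\le c\int_{\RR^d}|D^dg|\,dx .
\]

{\rm(b)} If $X$ is a closed $d$-manifold and $g\in C^\infty(X)$, then
\[
\int_\RR\beta(\{g=t\})\,dt\le C\|g\|_{W_1^d(X)}.
\]
\end{Lm}

\begin{proof}
(a) For $d=1$ the assertion follows from \eqref{banach}. Let $d\ge2$. By Sard's theorem, for almost every $t\ne0$ the set $Y=\{g=t\}$ is a closed smooth hypersurface or is empty. By \eqref{CL}, the first integral is at most $c\,\cK_{d-1}(g)$, and Theorem~\ref{thA} applies.

Now let $H^+$ be a closed half-space bounded by a hyperplane $H$. For any compact $Y$, inequality \eqref{MV1} gives
\[
\beta(Y\cap H^+)\le\beta(Y)+\beta(Y\cap H).
\]
Use this successively for the $2d$ half-spaces that define $Q^d$. We get
\[
\beta(Y\cap Q^d)\le\sum_L\beta(Y\cap L),
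\]
where $L$ runs over the affine hulls of all faces of $Q^d$, including $\RR^d$ itself.

A vertex contributes for a single value of $t$ only. If $\dim L=l\ge1$, the estimate of the first integral in dimension $l$ gives
\[
\int_{\RR\setminus\{0\}}\beta(L\cap\{g=t\})\,dt\le c\int_L|D^l(g|_L)|\le c\int_{\RR^d}|D^dg|\,dx .
\]
The last step uses the fundamental theorem of calculus in the $d-l$ variables normal to $L$.

(b) Embed $X$ in some $\RR^N$, and give it the induced metric. Let $\Sigma$ be a regular level set of $g$, and let $\xi$ be a unit normal to $\Sigma$ in $\RR^N$. Up to sign, $A_\xi$ equals $\langle\xi,\nu_g\rangle A_g$ plus a bounded term coming from the second fundamental form of $X$. By \eqref{expand},
\[
|\det A_\xi|\le C\sum_{j=0}^{d-1}|\Lambda^jA_g| .
\]
Sard's theorem and \eqref{CL} bound the integral in (b) by $C\sum_{j<d}\cK_j(g)$. It remains to apply Corollary~\ref{corM}.
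\end{proof}

\subsection{Proof of Theorem \ref{thB}}
There are smooth functions $f_i$ such that
\[
\epsilon_i:=\max_X|f-f_i|\to0,\qquad\|f_i\|_{W_1^d}\le C\|f\|_{BV^d(X)} .
\]
On a closed manifold they are obtained by a partition of unity and mollification. On the cube, first dilate $f$ about the center and mollify. Then extend by the reflection method to a compactly supported $C^d$ function, and mollify again. In this case the $f_i$ are compactly supported in $\RR^d$, and the norm above is taken over $\RR^d$. Below, all level and sublevel sets are taken inside $X$.

By Lemma~\ref{smooth}, there are measurable functions $N_i:\RR\to[0,\infty]$ such that
\[
\beta(\{f_i=t\})\le N_i(t)\quad\text{for all }t,\qquad\int_\RR N_i\,dt\le C\|f\|_{BV^d(X)} .
\]
Inequality \eqref{MV1} gives $\beta(\{f_i\le t\})\le\beta(X)+N_i(t)$.

Fix $t$, and take finitely many linearly independent classes in $\check H^*(\{f\le t\})$. By continuity of \v Cech cohomology, they are restrictions of classes defined on $\{f\le t+\eta\}$ for some $\eta>0$. For large $i$,
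\[
\{f\le t\}\subset\{f_i\le t+\epsilon_i\}\subset\{f\le t+\eta\},
\]
so the restrictions of these classes to the middle set are independent. Therefore
\begin{equation}\label{sub}
\beta(\{f\le t\})\le\beta(X)+\liminf_{i\to\infty}N_i(t+\epsilon_i).
\end{equation}
The same argument applied to $-f$ gives
\[
\beta(\{f\ge t\})\le\beta(X)+\liminf_{i\to\infty}N_i(t-\epsilon_i).
\]
Hence, by \eqref{MV2},
\begin{equation}\label{lev}
\beta(\{f=t\})\le3\beta(X)+\liminf_{i\to\infty}N_i(t+\epsilon_i)+\liminf_{i\to\infty}N_i(t-\epsilon_i).
\end{equation}

Integrate \eqref{sub} and \eqref{lev} over $[\min f,\max f]$ and apply Fatou's lemma. The length of this interval is at most $C\|f\|_{BV^d(X)}$, by the embedding $W_1^d\subset L_\infty$ applied to the $f_i$. This proves \eqref{B1}.

Let now $X=Q^d$. The left-hand side of \eqref{B1} does not change when a constant is added to $f$. The standard estimate of intermediate derivatives gives
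\begin{equation}\label{cube}
\|f-f(0)\|_{BV^d(Q^d)}\le c\,\bigl(|D^df|(\operatorname{int}Q^d)+\osc f\bigr).
\end{equation}
By the equivalence from \cite{BB} recalled after \eqref{var}, $|D^df|(\operatorname{int}Q^d)\le c\,|f|_V$. This proves the last assertion of the theorem.\qed

\subsection{Proof of Corollary \ref{corbar}}
For a regular value $t$, the number of bars containing $t$ equals $\beta(\{f\le t\})$. The finite bars lie in $[\min f,\max f]$. So their total length is at most the second integral in \eqref{B1}.\qed

\subsection{Proof of Corollary \ref{corVit}}
Let $h\in BV^k(\RR^k)$ be continuous and compactly supported. Integrating $\partial_1\cdots\partial_kh$ shows that $\osc h\le c\,|D^kh|(\RR^k)$. Apply \eqref{B1} and \eqref{cube}, after a dilation, on a cube containing $\operatorname{supp}h$ in its interior. We obtain
\begin{equation}\label{hom}
\int_{\RR\setminus\{0\}}\beta(\{h=t\})\,dt\le c\,|D^kh|(\RR^k).
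\end{equation}

Let $f_i$ be mollifications of $f$. They converge to $f$ uniformly, and $\int|D^kf_i|\le|D^kf|(\RR^d)$. For a $k$-plane $L$ put
\[
M(L):=\liminf_{i\to\infty}\int_L|D^kf_i|\,d\cH^k .
\]
If $M(L)<\infty$, then $h=f|_L$ belongs to $BV^k(L)$, and $|D^kh|(L)\le M(L)$. By Fatou's lemma and Fubini's theorem,
\[
\int M(L)\,dL\le c\,|D^kf|(\RR^d).
\]
Together with \eqref{hom}, this proves the corollary.\qed

\end{document}
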